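\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\calC{\mathcal{C}}
\newcommand\calE{\mathcal{E}}
\newcommand\calH{\mathcal{H}}
\newcommand\calJ{\mathcal{J}}
\newcommand\calL{\mathcal{L}}
\newcommand\calO{\mathcal{O}}
\newcommand\calS{\mathcal{S}}
\newcommand\calU{\mathcal{U}}
\newcommand\grD{\mathfrak{D}}
\newcommand\bfA{\mathbf{A}}
\newcommand\bfG{\mathbf{G}}
\newcommand\bfH{\mathbf{H}}
\newcommand\bfX{\mathbf{X}}
\newcommand\Lam{\Lambda}
\newcommand\lam{\lambda}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
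\newcommand\Aut{\operatorname{Aut}}
\newcommand\vol{\operatorname{vol}}
\newcommand\CT{\operatorname{CT}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[The Plancherel formula for a $G$-variety]{The Plancherel formula for an arbitrary $G$-variety over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive $p$-adic group and let $X$ be any smooth $G$-variety, spherical or not. We prove that $L^2(X)$ is a direct sum of integrals of unitarily induced representations over compact tori of unramified characters. Only finitely many tori occur in each Bernstein component, and the densities are rational functions without poles on these tori. The same holds for restriction and induction of irreducible unitary representations between reductive groups. In particular, relative discrete series vary in toric families, as conjectured by Sakellaridis and Venkatesh. For split $G$ we show that the real exponents of the unramified spectrum of $L^2(X)$ lie in a finite set independent of $X$. We also relate the functions used in the proof to the asymptotic Hecke algebra $\calJ(G)$ of Braverman and Kazhdan.
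\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Notation}
Throughout, $F$ is a non-archimedean local field, $\calO$ is its valuation ring, $\varpi$ is a uniformizer and $q$ is the order of the residue field. If a boldface letter stands for a variety over $F$, the same letter in ordinary type stands for its $F$-points.

We work with a connected reductive group $\bfG$, which need not be split. Choose a maximal split torus $\bfA$, with cocharacter lattice $\Lam$, and a special maximal compact subgroup $K_0$ adapted to it. For $\lam\in\Lam$ put $\varpi^\lam=\lam(\varpi)$. Let $\calH(G)\subset\calC(G)$ be the Hecke algebra and the Harish-Chandra Schwartz algebra. The letter $K$ always denotes a compact open subgroup, and $e_K\in\calH(G)$ is its idempotent.

For a parabolic subgroup $P$ with Levi group $M$, let $i_{GP}$ and $r_{GP}$ be normalized induction and the normalized Jacquet functor. Let $\Psi(M)=\Hom(\Lam_M,\CC^\times)$ be the torus of unramified characters of $M$ and $\Psi_u(M)$ its unitary part.

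The characters of a torus are written $e^\nu$. A \emph{binomial} is a function $e^\nu-c$ with $\nu\ne0$ and $c\in\CC^\times$. Compact tori are connected and carry the Haar measure of mass $1$. A \emph{toric fraction} on a compact torus $S$ is a function
$$
\frac{h}{\prod_j(e^{\nu_j}-c_j)},\qquad |c_j|\neq1,
$$
where $h$ is a trigonometric polynomial and the product is finite. It is a rational function with no poles on $S$.

\subsection{The Plancherel formula for the group}
Our model is the following theorem of Harish-Chandra (see \cite{Wal}, VIII.1 and V.2).

\begin{Thm}\label{T:hc}
For $f\in\calC(G)$ we have
\begin{equation}\label{E:hc}
f(g)=\sum_{(M,\delta)}\int_{\Psi_u(M)}\tr\big(\pi_\chi(g^{-1})\pi_\chi(f)\big)\,\mu_\delta(\chi)\,d\chi,
\qquad \pi_\chi=i_{GP}(\delta\otimes\chi).
\end{equation}
Here $\delta$ runs over the discrete series of Levi subgroups $M$, up to conjugacy and unramified twist. Finitely many terms belong to each Bernstein component, and $\mu_\delta$ is a toric fraction.
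\end{Thm}

The last assertion holds because $\mu_\delta$ is regular on $\Psi_u(M)$ and is a product of rational functions of one variable.

Thus the decomposition of $L^2(G)$ is algebraic in nature: the parameters run over tori and the densities are rational. One expression of this is the algebra $\calJ(G)$ of Braverman and Kazhdan \cite{BK}. It consists of those $f\in\calC(G)$ for which the operators $\pi_\chi(f)$ continue rationally in $\chi$, with no poles in a closed Weyl chamber determined by $P$. For split $\bfG$ its Iwahori part is Lusztig's asymptotic algebra (\cite{BK}, \cite{BKK}). In \cite{BK} and \cite{BK2} it is used to define a Schwartz space $\calJ(G)\cdot\calS_c(X)$ inside $L^2(X)$, where $X$ is the quotient of $G$ by the unipotent radical of a parabolic subgroup.

\subsection{Other spaces}
For which $G$-spaces $X$ is the decomposition of $L^2(X)$ algebraic in the same sense?

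For symmetric spaces the Plancherel formula is due to Delorme \cite{Del}. For wavefront spherical varieties, Sakellaridis and Venkatesh \cite{SV} reduce the problem to the spectra, discrete modulo the center, of boundary degenerations of $X$. Their Discrete Series Conjecture (\cite{SV}, 9.4.6) predicts that these spectra vary with the central character in toric families. It is one of the hypotheses of their scattering theorem. It holds when one can move the central character by twisting, and they check some other cases individually. The unramified spectrum of many spherical varieties is computed in \cite{Sak}. A related result on real spherical spaces is in \cite{KKOS}.

These works rely on the geometry of spherical varieties. For a general $X$ we know of no earlier result that rules out singular continuous spectrum, or a continuum of complementary series. We shall see that the decomposition is algebraic for every $X$.

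\subsection{The main theorem}\label{SS:cases}
We consider a unitary representation $\Pi$ of $G$, with a dense smooth subrepresentation $\calS$, of one of three kinds.

\medskip
(a) $F$ has characteristic $0$, $\bfX$ is any smooth $\bfG$-variety, $\Pi=L^2(X)$ is the space of square-integrable half-densities, and $\calS=\calS_c(X)$ consists of the locally constant ones with compact support.

(b) $\bfG\to\bfG'$ is a homomorphism of connected reductive groups, and $\calS$ is the restriction to $G$ of an irreducible unitary smooth representation of $G'$.

(c) $\bfH\subset\bfG$ is a connected reductive subgroup, and $\calS$ is compactly induced from an irreducible unitary smooth representation of $H$.

\medskip\noindent
We also allow $\calS$ to be replaced by a subrepresentation and $\Pi$ by its closure. So (a) includes $L^2(G/H)$ for every algebraic subgroup $\bfH$. It includes Whittaker inductions as well (see \ref{SS:whit}). Case (b) includes tensor products. In (b) and (c) the characteristic of $F$ is arbitrary.

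\begin{Thm}\label{T:main}
There is a countable family of triples $(P_i,\sigma_i,S_i)$, and for each $\chi\in S_i$ a $G$-invariant positive semi-definite Hermitian form $\la\ ,\ \ra_{i,\chi}$ on $\calS$, with the properties below. Here $P_i$ is a parabolic subgroup with Levi group $M_i$, $\sigma_i$ is an irreducible unitary representation of $M_i$, and $S_i\subset\Psi_u(M_i)$ is a compact subtorus. We put $\pi_{i,\chi}=i_{GP_i}(\sigma_i\otimes\chi)$.
\begin{enumerate}
\item Finitely many indices $i$ belong to each Bernstein component.
\item For $v,v'\in\calS$ the function $\chi\mapsto\la v,v'\ra_{i,\chi}$ is a toric fraction, which is zero for all but finitely many $i$, and
$$
\la v,v'\ra=\sum_i\int_{S_i}\la v,v'\ra_{i,\chi}\,d\chi .
$$
\item For almost all $\chi\in S_i$ the representation $\pi_{i,\chi}$ is irreducible, and the quotient of $\calS$ by the radical of $\la\ ,\ \ra_{i,\chi}$ is a sum of $m_i$ copies of it. The number $m_i\in\{1,2,\dots,\infty\}$ does not depend on $\chi$.
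\item We have
$$
\Pi\simeq\widehat{\bigoplus_i}\int^{\oplus}_{S_i^\circ}\pi_{i,\chi}^{\oplus m_i}\,d\chi,
$$
where $S_i^\circ$ is a fundamental domain for a finite group acting on $S_i$.
\end{enumerate}
\end{Thm}

Decompose $\Pi=\int\Pi_\omega$ under the center of $G$. The integral of the discrete parts of the $\Pi_\omega$ is called the part of $\Pi$ which is discrete modulo the center.

\begin{Cor}\label{C:disc}
\begin{enumerate}
\item For every $K$, only finitely many isomorphism classes of irreducible subrepresentations of $\Pi$ have a non-zero $K$-fixed vector.
\item The part of $\Pi$ which is discrete modulo the center is the sum of those terms in Theorem \ref{T:main}(4) for which restriction of characters from $S_i$ to the center of $G$ has finite kernel.
\end{enumerate}
\end{Cor}

For a spherical variety, (2) is the description by toric families predicted by the Discrete Series Conjecture.

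\subsection{An arithmetic refinement}
Theorem \ref{T:main} does not say which $\sigma_i$ occur for a given $X$. For the unramified spectrum we can restrict them uniformly in $X$.

Suppose that $\bfG$ is split, with Weyl group $W$, and that $\Pi=L^2(X)$. Write $q=p^e$ with $p$ prime, and let $\Lam^\vee$ be the lattice dual to $\Lam$. The Satake parameters of the unramified $\pi_{i,\chi}$ fill out a finite $W$-stable set $\grD(X)$ of cosets of compact subtori in $\Psi(A)=\Lam^\vee\otimes\CC^\times$.

\begin{Thm}\label{T:arith}
\begin{enumerate}
\item Every member of $\grD(X)$ has the form $s\,q^{\xi}S$, where $S$ is a compact subtorus, $s$ has finite order and $\xi\in\Lam^\vee\otimes\QQ$.
\item If $s\,q^\xi S\in\grD(X)$ is written in this way and $\gamma\in\Aut(\CC)$ fixes $q^{1/2}$, then $\gamma(s\,q^\xi)S\in\grD(X)$.
\item We have $4en\,\xi\in\Lam^\vee$ for some $n$ with $1\le n\le|W|$. The exponent $\xi$ belongs to a finite set which depends only on $\bfG$ and $F$.
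\end{enumerate}
\end{Thm}

For spherical varieties and for reductive stabilizers, Arthur's conjectures suggest that $2\xi$ is the semisimple member of an $\mathfrak{sl}_2$-triple in the dual Lie algebra (\cite{Clo}, \cite{SV}). We do not prove this stronger statement.

\subsection{The method}
The appendix to \cite{BK} exhibits an element of $\calJ(SL(2,F))$ whose values form a geometric progression on each of two rays. Section \ref{S:pe} studies the analogous functions of several variables. In Section \ref{S:center} we show that the moments of the spectral measure of the Bernstein center on $\Pi$ are functions of this kind. Section \ref{S:moment} shows that this alone determines the shape of the measure, and it is the heart of the paper. The theorems are proved in Section \ref{S:proof}, and Section \ref{S:J} returns to $\calJ(G)$.

Spectral measures carried by cosets of compact tori are familiar from the residue calculus of Langlands \cite{Lan} and from its local forms \cite{Hei}, \cite{Opd}. There one starts from an explicit formula involving intertwining operators. Our argument needs no such formula for $\Pi$.

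\section{Piecewise exponential functions}\label{S:pe}

\subsection{Types}
Let $\Lam'$ be a lattice. A \emph{type} on $\Lam'$ consists of a finite set $\calL$ of linear forms $\Lam'\to\ZZ$, a finite set $\calE$ of characters $\Lam'\to\CC^\times$, and an integer $N$. An \emph{elementary function} of this type is a product $c\cdot h\cdot1_Q$. Here $c\in\calE$, $h$ is a polynomial of degree at most $N$, and $Q\subset\Lam'$ is defined by finitely many inequalities $\ell_j\ge b_j$ with $\ell_j\in\calL$ and $b_j\in\ZZ$. A function has this type if it is a finite linear combination of elementary ones. It is \emph{piecewise exponential} if it has some type.

The constants $b_j$ are not part of the type. So the functions of a given type form a module over $\CC[\Lam']$, which acts by $(e^\nu f)(\lam)=f(\lam+\nu)$. Sums, products and affine pull-backs have types which depend only on the given types and on the linear part of the map. Congruence conditions are allowed, since they are linear combinations of characters.

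Let $\Gamma$ be the group of numbers $\zeta q^r$, where $\zeta$ is a root of unity and $r\in\QQ$. A type is \emph{$\Gamma$-rational} if its characters take values in $\Gamma$.

For powers of $q$ the next lemma is a standard tool in $p$-adic integration (\cite{Den1}, \cite{CL}).

\begin{Lem}\label{L:sum}
Let $f$ be piecewise exponential on $\Lam'\times\ZZ^r$, and assume that $\Sigma f(\lam)=\sum_nf(\lam,n)$ converges absolutely for all $\lam$. Then $\Sigma f$ has a type which depends only on the type of $f$, and which is $\Gamma$-rational if that one is. If $\gamma\in\Aut(\CC)$ and $\gamma\circ f$ is also absolutely summable, then $\Sigma(\gamma\circ f)=\gamma\circ\Sigma f$.
\end{Lem}

\begin{proof}
We may assume that $r=1$. Let $ch1_Q$ be an elementary summand of $f$. There is a unique function $\Phi=c\tilde h$, with $\tilde h$ a polynomial, such that
$$
\Phi(\lam,n+1)-\Phi(\lam,n)=c(\lam,n)h(\lam,n)
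$$
and such that $\tilde h(\lam,0)=0$ if $c(0,1)=1$. For fixed $\lam$, the set $Q$ cuts out an interval $a(\lam)\le n<b(\lam)$. Define the formal sum of $ch1_Q$ to be $0$ if this interval is empty, and $\Phi(\lam,b(\lam))-\Phi(\lam,a(\lam))$ otherwise, where $\Phi(\lam,\pm\infty)=0$.

Let $d$ be the product of the non-zero coefficients of $n$ in the members of $\calL$. On each coset of $d\Lam'$, the finite endpoints $a$ and $b$ are a maximum and a minimum of affine functions, whose linear parts are determined by $\calL$. A character of $d\Lam'$ extends to $\Lam'$, and the extension takes values in $\Gamma$ if the character does. So the formal sum has a type of the required kind.

Let $f'$ be the sum of the formal sums. For fixed $\lam$ and large $R,R'$ we have
$$
\sum_{-R'\le n<R}f(\lam,n)=f'(\lam)+E(R)+E'(R'),
$$
where $E$ and $E'$ are exponential polynomials without constant term. They converge at infinity, and a convergent exponential polynomial tends to its constant term. Hence $f'=\Sigma f$. The last assertion holds because formal summation commutes with $\gamma$.
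\end{proof}

The lemma also applies to summation over the fibers of any affine map of lattices: multiply by the characteristic function of the graph.

\begin{Lem}\label{L:finite}
For every type there is a product $\Delta$ of binomials such that $\Delta f$ has finite support for all $f$ of this type. For a $\Gamma$-rational type the constants of the binomials lie in $\Gamma$.
\end{Lem}

\begin{proof}
We may assume that $\Lam'\neq0$ and that $\calL$ spans the dual of $\Lam'\otimes\QQ$. Choose a non-zero lattice vector $\nu$ on every line which is cut out by a subset of $\calL$. Let $\Delta$ be the product of the $(e^\nu-c(\nu))^{N+1}$ over these $\nu$ and over $c\in\calE$.

Let $f=ch1_Q$ be elementary. The value $(\Delta f)(\lam)$ depends only on the restriction of $f$ to $\lam+\Sigma$, where $\Sigma$ is the finite set of exponents of $\Delta$. Call an inequality of $Q$ active at $\lam$ if it holds at some, but not all, points of $\lam+\Sigma$. For all but finitely many $\lam$ the active forms do not span, and so they all vanish on one of the vectors $\nu$.

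On $\lam+\Sigma$ the function $f$ is either $0$ or $ch1_{Q'}$, where $Q'$ is defined by the active inequalities. Since $Q'+\nu=Q'$, the function $ch1_{Q'}$ is killed by $(e^\nu-c(\nu))^{N+1}$. Thus $(\Delta f)(\lam)=0$.
\end{proof}

\begin{Lem}\label{L:fraction}
Let $S$ be a compact torus.
\begin{enumerate}
\item The Fourier coefficients of a toric fraction on $S$ form a piecewise exponential function, whose type depends only on the denominator.
\item Let $h$ be a trigonometric polynomial and $\Delta$ a product of binomials. If $h/\Delta$ is integrable on $S$, then it is a toric fraction whose denominator divides $\Delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), expand each $(e^{\nu_j}-c_j)^{-1}$ into a geometric series which converges on $S$, and apply Lemma \ref{L:sum}.

For (2), factor $\Delta$ into binomials with primitive exponents. These are irreducible. Cancel those which divide $h$. Suppose that a factor $e^\nu-c$ with $|c|=1$ remains. Its zeros in $S$ form a real hypersurface, which is Zariski dense in its complex zero set. So the numerator is non-zero at some point of this hypersurface. Near that point $|h/\Delta|$ is at least a constant divided by the distance to the hypersurface, which is not integrable.
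\end{proof}

\section{A moment problem}\label{S:moment}

\subsection{Hermitian points}\label{SS:herm}
Let $T$ be a complex torus with maximal compact subgroup $T_u$, and put $t^\dagger=\bar t^{-1}$. Let $W$ be a finite group of transformations of $T$ of the form $w(t)=u_w\cdot\bar w(t)$, where $u_w\in T_u$ and $\bar w$ is an algebraic automorphism. These transformations commute with $\dagger$. Put
$$
Y_w=\{t\in T:\ t^\dagger=w(t)\},\qquad Y=\bigcup_{w\in W}Y_w .
$$
If $t\in Y_w$, then $ts\in Y_w$ if and only if $s^\dagger=\bar w(s)$. This says that $\bar w$ fixes the unitary part of $s$ and inverts its positive part.

A \emph{unitary coset} is a set $D=tS$, where $t\in T$ is arbitrary and $S\subset T_u$ is a compact subtorus. We write $\beta_D$ for its $S$-invariant probability measure. The notion of a toric fraction on $D$ does not depend on the base point. A compact torus is not a finite union of cosets of proper closed subgroups. Therefore
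\begin{equation}\label{E:herm}
tS\subset Y\ \Longrightarrow\ tS\subset Y_w\ \text{ for some $w$ such that $\bar w$ is trivial on $S$.}
\end{equation}

The \emph{moment function} of a compactly supported complex measure $\beta$ on $T$ is the function $\nu\mapsto\int e^\nu\,d\beta$ on the character lattice. Only holomorphic monomials enter this definition.

\begin{Thm}\label{T:moment}
For every type there is a finite set $\grD$ of unitary cosets contained in $Y$ with the following property. Every compactly supported complex measure $\beta$ on $Y$ whose moment function has this type is of the form
$$
\beta=\sum_{D\in\grD}R_D\,\beta_D ,
$$
where the $R_D$ are toric fractions.
\end{Thm}

Such a decomposition is unique, because the measures $\beta_D$ for distinct $D$ are mutually singular. The proof of existence needs two lemmas.

\begin{Lem}\label{L:dense}
If $E\subset Y$ is compact, then $\CC[T]$ is dense in the space $C(E)$ of continuous functions. Hence a compactly supported measure on $Y$ is determined by its moment function.
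\end{Lem}

\begin{proof}
We may assume that $E$ is $W$-stable. For $z\in\CC[T]^W$ the function $z^*(t)=\overline{z(t^\dagger)}$ lies in $\CC[T]^W$ and equals $\bar z$ on $Y$. By the Stone--Weierstrass theorem, the closure of $\CC[T]$ contains $C(E/W)$. A given $f\in C(E)$ agrees with a Laurent polynomial on any one $W$-orbit, so it is close to that polynomial near the orbit. Glue these polynomials by a partition of unity on $E/W$.
\end{proof}

For a compact torus $S$, let $S_\CC$ be its complexification and $\arg:S_\CC\to S$ the projection to the unitary part. Let $\CT(f)$ be the constant term of $f\in\CC[S_\CC]$. It is the average of $f$ over any coset of $S$.

\begin{Lem}\label{L:stein}
Let $E\subset S_\CC$ be a compact set such that $\CC[S_\CC]$ is dense in $C(E)$ and $\arg(E)\ne S$. Suppose that $h\in\CC[S_\CC]$ and that the functional $f\mapsto\CT(hf)$ is given by a measure on $E$. Then $h=0$.
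\end{Lem}

\begin{proof}
We may assume that $E\ne\emptyset$, so that $d=\dim S\ge1$. If $|f(t)|\le\sup_E|f|$ for all Laurent polynomials $f$, then evaluation at $t$ extends to a character of $C(E)$, and so $t\in E$. Thus $E$ is polynomially convex. It therefore has arbitrarily small Stein neighborhoods $\calU$ on which every holomorphic function is a locally uniform limit of Laurent polynomials (\cite{Hor}, Chapter 5). Choose one such that $\arg(\calU)$ misses a point of $S$.

Let $t_1,\dots,t_d$ be coordinates and put $\theta_j=t_j\,\partial/\partial t_j$. The class of the form $\bigwedge dt_j/t_j$ comes from $H^d(S,\CC)$, so it vanishes on $\calU$. The cohomology of a Stein manifold is computed by holomorphic forms. Hence $1=\sum\theta_jg_j$ with $g_j$ holomorphic on $\calU$. Approximate the $g_j$ by Laurent polynomials $g_{j,k}$, and put $f_k=1-\sum_j\theta_jg_{j,k}$. Then $\CT(f_k)=1$, and $f_k\to0$ locally uniformly on $\calU$.

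Write $h=\sum h_\nu e^\nu$ and fix $\nu_0$. Choose a polynomial $\phi$ with $\phi(0)=1$ and with $\phi(\nu_0-\nu)=0$ for all the other exponents $\nu$ of $h$. Then
$$
\CT\big(h\cdot e^{-\nu_0}\phi(\theta)f_k\big)=h_{\nu_0}.
$$
But $e^{-\nu_0}\phi(\theta)f_k\to0$ uniformly on $E$. So $h_{\nu_0}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:moment}}\label{SS:momentproof}
Call a translate of a connected algebraic subtorus a complex coset. Let $Z$ be a finite union of complex cosets of dimension at most $d$. We prove by induction on $d$ that the theorem holds for measures supported in $Y\cap Z$, with $\grD$ depending only on the type and on $Z$. The induction starts with $Z=\emptyset$, and the case $Z=T$ is the theorem.

Let $C=tS_\CC$ be a component of $Z$ of dimension $d$. Choose a product $B$ of binomials which vanishes on the other components but not identically on $C$. Then $B\beta$ is supported in $C$, and its moment function has the given type.

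Choose a sublattice of characters of $T$ which maps isomorphically onto the character lattice of $S$. Its elements form a basis of $\CC[C]$. Restrict the moment function to this sublattice and apply Lemma \ref{L:finite}. We get a product $\Delta_C$ of binomials, divisible by $B$, not identically zero on $C$ and independent of $\beta$, such that
\begin{equation}\label{E:ct}
\int f\,\Delta_C\,d\beta=\CT(h\cdot f|_C)\qquad(f\in\CC[T])
\end{equation}
for some $h\in\CC[C]$. There are two cases.

\medskip\noindent
{\em Case 1: $C\cap Y$ contains a coset $D$ of $S$.} Fix such a $D$. By \eqref{E:ct}, the measures $\Delta_C\beta$ and $h\beta_D$ have the same moments. Both are supported in $Y$, so they are equal by Lemma \ref{L:dense}. Thus on $C\setminus\{\Delta_C=0\}$ we have $\beta=R_D\beta_D$, where $R_D=h/\Delta_C$. Since $\beta$ has finite total variation, $R_D$ is integrable on $D$. By Lemma \ref{L:fraction}, it is a toric fraction, and the moment function of $R_D\beta_D$ has a type independent of $\beta$.

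\medskip\noindent
{\em Case 2: $C\cap Y$ contains no coset of $S$.} Identify $C$ with $S_\CC$. By \ref{SS:herm}, each set $\arg(C\cap Y_w)$ lies in a coset of a proper closed subgroup of $S$, or is empty. So $\arg(C\cap Y)\ne S$. Lemmas \ref{L:dense} and \ref{L:stein}, applied to the support of $\Delta_C\beta$, show that $h=0$. Hence $\Delta_C\beta=0$.

\medskip
Now subtract from $\beta$ all the measures $R_D\beta_D$ found in Case 1. The difference is a compactly supported measure on $Y$, and its moment function has a type independent of $\beta$. It is supported on the lower-dimensional components of $Z$ and on the sets $C\cap\{\Delta_C=0\}$. These make up a finite union of complex cosets of dimension less than $d$, which does not depend on $\beta$. The induction hypothesis applies. \qed

\section{Moments of the Bernstein center}\label{S:center}

\subsection{Constructible functions}
Let $\Lam'$ be a lattice, possibly zero. A function $\psi$ on $\Lam'\times G$ is \emph{constructible} if it is invariant on both sides under some $K$, and if the function
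$$
\psi_{x,y}(\nu,\lam)=\psi(\nu,x\varpi^\lam y)
$$
is piecewise exponential on $\Lam'\times\Lam$ for all $x,y\in G$. For the spherical Hecke algebra, constructibility results of this kind were obtained in \cite{CCH}.

\begin{Lem}\label{L:int}
Let $\psi$ be constructible and $K$-bi-invariant, and let $\psi(\nu,\cdot)$ be integrable for every $\nu$. Then $\nu\mapsto\int_G\psi(\nu,g)\,dg$ is piecewise exponential. Its type depends only on a common type of the $\psi_{x,y}$, where $(x,y)$ runs over a finite set determined by $K$.
\end{Lem}

\begin{proof}
Let $M_0$ be the centralizer of $A$. The double cosets $K_0mK_0$ are indexed by the dominant elements of $\Lam_{M_0}$, a lattice which contains $\Lam$ with finite index. The volume of $K_0mK_0$ is a modulus character of $m$ times a constant which depends only on the face of the chamber containing $m$ (cf. \cite{Mac}). So there are finitely many $m_j\in M_0$, and piecewise exponential functions $\kappa_j$ on $\Lam$, such that
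$$
\int_G\psi(\nu,g)\,dg=\sum_j\sum_{\lam\in\Lam}\kappa_j(\lam)\int_{K_0\times K_0}\psi(\nu,km_j\varpi^\lam k')\,dk\,dk' .
$$
The inner integral is a finite sum. Apply Lemma \ref{L:sum}.
\end{proof}

\subsection{Matrix coefficients}
Let $\delta$ be an irreducible representation of a Levi subgroup $M$. By restriction to $K_0$, we realize all the representations $\pi_\chi=i_{GP}(\delta\otimes\chi)$ on one space $V$. For $v\in V$ and a smooth functional $v'$ on $V$ we have a finite expansion
$$
v'\big(\pi_\chi(\varpi^\lam)v\big)=\sum_{\nu\in\Lam_M}C_{v,v'}(\nu,\lam)\,\chi(\nu).
$$

\begin{Lem}\label{L:coef}
All the functions $C_{v,v'}$ have a common type.
\end{Lem}

\begin{proof}
Partition $\Lam$ into finitely many sets $\lam_0+\NN\lam_1+\dots+\NN\lam_k$, where $\lam_1,\dots,\lam_k$ are linearly independent and lie in one closed Weyl chamber. It is enough to treat one such set. For $g\in G$, the vector $\pi_\chi(g)v$ is a combination of fixed vectors whose coefficients are monomials in $\chi$. So we may assume that $\lam_0=0$.

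Choose $K\subset K_0$ which fixes $v,v'$ and has Iwahori decompositions adapted to the chamber. Put $T_i(\chi)=\pi_\chi(e_K\varpi^{\lam_i}e_K)$. We use two facts from \cite{Cas}, \S4.1. First,
$$
\pi_\chi\big(e_K\varpi^{\sum n_i\lam_i}e_K\big)=\prod_iT_i(\chi)^{n_i}\quad\text{on }V^K.
$$
Second, $V^K$ is the sum of a subspace on which $T_i(\chi)$ is nilpotent and a subspace which embeds in the unnormalized Jacquet module for the parabolic contracted by $\varpi^{\lam_i}$. On the latter subspace $T_i(\chi)$ acts as the central element $\varpi^{\lam_i}$ of the Levi group.

By the geometric lemma, this Jacquet module has length at most some $N$ independent of $\chi$. On each of its irreducible subquotients, $\varpi^{\lam_i}$ acts by one of finitely many monomials $c_{ij}\chi(\nu_{ij})$. Neither $N$ nor the monomials depend on $K$. Therefore
$$
\sum_{n\in\NN^k}v'\Big(\prod_iT_i(\chi)^{n_i}v\Big)\,x_1^{n_1}\cdots x_k^{n_k}
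=\frac{h(\chi,x)}{\prod_{i,j}\big(1-c_{ij}\chi(\nu_{ij})x_i\big)^N},
$$
where $h$ is a polynomial in $x$ and a Laurent polynomial in $\chi$. The denominator is independent of $v,v'$. Expand its inverse into geometric series and apply Lemma \ref{L:sum}.
\end{proof}

\begin{Cor}\label{C:packet}
Let $R$ be a toric fraction on $\Psi_u(M)$. Then
$$
\psi(\nu,g)=\int_{\Psi_u(M)}\chi(\nu)R(\chi)\,v'\big(\pi_\chi(g)v\big)\,d\chi
$$
is constructible on $\Lam_M\times G$. The $\psi_{x,y}$ have a type which depends only on $P$, $\delta$ and the denominator of $R$.
\end{Cor}

\begin{proof}
As in the last proof, $x$ and $y$ can be absorbed into $v'$ and $v$. Up to the sign of $\nu$, the function $\psi_{1,1}$ is the convolution in $\nu$ of $C_{v,v'}$ with the Fourier coefficients of $R$. Use Lemmas \ref{L:coef}, \ref{L:fraction}(1) and \ref{L:sum}.
\end{proof}

\subsection{The center}\label{SS:center}
Let $\Omega$ be the Bernstein component of a unitary cuspidal representation $\rho$ of a Levi subgroup $L$, and put $T=\Psi(L)$. Let $W$ be the finite group of transformations $t\mapsto u\cdot\bar w(t)$ of $T$, where $\bar w\in N_G(L)/L$ and $u\in T$ satisfy $\bar w\rho\simeq\rho\otimes u$. Such a $u$ is unitary, so we are in the situation of \ref{SS:herm}.

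By \cite{BD}, we have $\Omega=T/W$, and $\CC[T]^W$ acts on every smooth representation (by zero on the other components). The Hermitian dual of a representation induced from $\rho\otimes t$ is induced from $\rho\otimes t^\dagger$. So on a unitary representation the adjoint of $z$ is $z^*(t)=\overline{z(t^\dagger)}$. For $\nu\in\Lam_L$ put
$$
z_\nu=\frac1{|W|}\sum_{w\in W}e^\nu\circ w .
$$

\begin{Lem}\label{L:kernel}
Let $f\in\calC(G)$, and suppose that the matrix entries of all the operators $\pi_\chi(f)$ in \eqref{E:hc} are toric fractions. Then $\psi(\nu,g)=(z_\nu f)(g)$ is constructible. For $f\in\calH(G)$ the $\psi_{x,y}$ have a type which depends only on $\Omega$.
\end{Lem}

\begin{proof}
Apply \eqref{E:hc} to $z_\nu f$. Only the finitely many pairs $(M,\delta)$ in $\Omega$ contribute. We may assume that $M\supset L$ and that $\delta$ has cuspidal support $(L,\rho\otimes t_0)$. Then $z_\nu$ acts on $\pi_\chi$ by the scalar $z_\nu(t_0\chi)$. This is the average over $w\in W$ of terms $c_w(\nu)\chi(a_w\nu)$, where $c_w$ is a character of $\Lam_L$ and $a_w:\Lam_L\to\Lam_M$ is a homomorphism. Now use Corollary \ref{C:packet}. If $f\in\calH(G)$, then $\pi_\chi(f)$ is polynomial in $\chi$, and the only denominators are those of the $\mu_\delta$.
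\end{proof}

The following proposition is all that the proof of Theorem \ref{T:main} uses about the origin of $\Pi$.

\begin{Prop}\label{P:moments}
Let $\calS$ be as in \ref{SS:cases}. For fixed $\Omega$ and $K$, the functions $\nu\mapsto\la z_\nu v,v'\ra$ with $v,v'\in\calS^K$ have a common type.
\end{Prop}

In case (a) we need a theorem of Denef (\cite{Den1}; \cite{Den2}, \S1). Here ``definable'' means definable by a first-order formula in the valued field $F$, with constants, and with variables in $F$ and in the value group $\ZZ$.

\begin{Thm}\label{T:denef}
Let $F$ have characteristic $0$, and let $Z_{y,n}$ be a definable family of bounded subsets of $F^m$, where $y\in F^k$ and $n\in\ZZ^r$. Then $\vol(Z_{y,n})$ belongs to the $\QQ$-algebra generated by the functions $\theta$ and $q^\theta$, where $\theta$ runs over the definable $\ZZ$-valued functions of $(y,n)$.
\end{Thm}

By elimination of quantifiers (see the same references), such a $\theta$ is affine in $n$ on each of finitely many pieces given by linear inequalities and congruences. The moduli and the linear parts which occur come from a finite list independent of $y$. So the functions $n\mapsto\vol(Z_{y,n})$ have a common $\Gamma$-rational type.

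\subsection{Proof of Proposition \ref{P:moments}}\label{SS:momentsproof}
We have
$$
\la z_\nu v,v'\ra=\int_G(z_\nu e_K)(g)\,\la gv,v'\ra\,dg .
$$
By Lemmas \ref{L:int} and \ref{L:kernel}, it is enough to prove the following for every $K$:

\medskip
($*$) the functions $\lam\mapsto\la\varpi^\lam v,v'\ra$ with $v,v'\in\calS^K$ have a common type.

\medskip\noindent
We check ($*$) in cases (a) and (b), and we treat (c) directly.

\medskip\noindent
{\em Case} (a). Cover $\bfX$ by finitely many affine open sets $\bfX_j$, each with an \'etale map $u_j$ to an affine space and a closed embedding into another one. Let $\omega_j$ be the pull-back under $u_j$ of the standard volume form. Call $B\subset X_j$ a ball if it is the intersection of $X_j$ with a ball of the ambient space and $u_j$ is injective on it. The balls form a definable family. The half-densities $b_B=1_B|\omega_j|^{1/2}$ span $\calS_c(X)$, so the $e_Kb_B$ span $\calS_c(X)^K$.

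Choose $m$ such that $A_m=\Lam\otimes(1+\varpi^m\calO)$ lies in $K$. The group $\varpi^\ZZ(1+\varpi^m\calO)$ is a finite union of cosets of $(F^\times)^l$ for some $l$. Hence the sets $\varpi^\lam A_m$ form a definable family indexed by $\lam$. For balls $B\subset X_j$ and $B'\subset X_{j'}$ we have, up to a constant factor,
$$
\la\varpi^\lam e_Kb_B,\,e_Kb_{B'}\ra=\sum_{n\in\ZZ}q^{-n/2}\vol(Z_{B,B',\lam,n}).
$$
Here $Z_{B,B',\lam,n}$ is the set of $(k,a,k',x)\in K\times\varpi^\lam A_m\times K\times B'$ such that, for $g=kak'$, the point $x$ lies in $gB$ and $g_*\omega_j/\omega_{j'}$ has valuation $n$ at $x$.

Use $u_{j'}$ as coordinates on $B'$, and finitely many similar charts on $K$. On $\varpi^\lam A_m$ the Haar measure of $A$ is the additive measure times a power of $q$ which is linear in $\lam$. So Theorem \ref{T:denef} and Lemma \ref{L:sum} give ($*$), with a $\Gamma$-rational type.

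\medskip\noindent
{\em Case} (b). The image of $\bfA$ lies in a maximal split torus of $\bfG'$. Apply Lemma \ref{L:coef} to the group $G'$ with $M=G'$, sum over $\nu$, and pull back to $\Lam$.

\medskip\noindent
{\em Case} (c). Let $\sigma$ be the representation of $H$. We may assume that a maximal split torus of $\bfH$ lies in $\bfA$. The space $\calS$ is a quotient of $\calH(G)\otimes\sigma$, and
$$
\la z_\nu(f\otimes u),f'\otimes u'\ra=\int_H\big(z_\nu(f'^{*}*f)\big)(h)\,\la\sigma(h)u,u'\ra\,dh,
$$
where $f'^{*}(g)=\overline{f'(g^{-1})}$. By Lemmas \ref{L:kernel} and \ref{L:coef}, the integrand $\psi$ is constructible on $\Lam_L\times H$, and the $\psi_{x,y}$ have a type which depends only on $\Omega$ and $\sigma$. Apply Lemma \ref{L:int} to the group $H$. \qed

\subsection{Whittaker inductions}\label{SS:whit}
Let $\widetilde\bfX\to\bfX$ be a $\bfG$-equivariant torsor under the additive group, and let $\psi$ be a non-trivial character of $F$. They define twisted spaces $\calS_c(X,\psi)\subset L^2(X,\psi)$. For a Whittaker induction, the multiplicative group acts on $\widetilde\bfX$, commutes with $\bfG$, and rescales the additive group by a non-trivial character.

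Regard $f\in\calS_c(X,\psi)$ as a half-density on $\widetilde X$, and average it over a fixed small compact open subgroup of $F^\times$. Along each fiber the result is the Fourier transform of a locally constant function with compact support. So it lies in $\calS_c(\widetilde X)$. By the Plancherel formula for $F$, this $G$-equivariant map is a multiple of an isometry. Thus $L^2(X,\psi)$ falls under case (a).

\section{Proofs of Theorems \ref{T:main} and \ref{T:arith}}\label{S:proof}

\subsection{Representations along a coset}
We keep the notation of \ref{SS:center}. Let $D=t_0S$ be a unitary coset contained in $Y$, and put $\rho_0=\rho\otimes t_0$. A Weyl-invariant scalar product identifies the Lie algebra of $S$ with a space of real cocharacters of the split center of $L$. Let $M\supset L$ be the centralizer of this space. It is a Levi subgroup, and $S\subset\Psi_u(M)\subset\Psi_u(L)$. An element of $N_G(L)$ which acts trivially on $S$ belongs to $M$.

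Choose a parabolic $P$ with Levi group $M$. Let $\sigma_1,\dots,\sigma_k$ be the irreducible representations of $M$ with cuspidal support $(L,\rho_0)$, and put $\pi_{j,\chi}=i_{GP}(\sigma_j\otimes\chi)$. The first part of the next lemma is the usual generic irreducibility theorem (see \cite{Ren}, VI.8), which we need along a subtorus.

\begin{Lem}\label{L:irr}
There is a product $\Delta_0$ of binomials on $S_\CC$ such that the following holds whenever $\Delta_0(\chi)\ne0$.
\begin{enumerate}
\item The $\pi_{j,\chi}$ are irreducible and pairwise non-isomorphic. They are all the irreducible representations of $G$ with cuspidal support $(L,\rho_0\otimes\chi)$.
\item If $\chi\in S$ and $\pi_{j,\chi}$ is unitarizable, then so is $\sigma_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
We impose two conditions on $\chi\in S_\CC$.

(i) Every element of $N_G(L)$ which fixes $\rho_0\otimes\chi$ lies in $M$.

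(ii) The rank one intertwining operators for $\rho_0\otimes\chi$, attached to the roots outside $M$, are regular and bijective.

For $w\in N_G(L)$ outside $M$, the homomorphism $\chi\mapsto w(\chi)\chi^{-1}$ is non-trivial on $S_\CC$, and (i) asks it to avoid a finite set. Each condition in (ii) excludes finitely many points of a one-dimensional quotient of $T$, onto which $S_\CC$ maps. So (i) and (ii) hold off the zeros of a product of binomials.

By (i) and the geometric lemma, $\sigma_j\otimes\chi$ is the only constituent of $r_{GP}(\pi_{j,\chi})$ with cuspidal support $(L,\rho_0\otimes\chi)$ in $M$, and it occurs once. In particular the $\pi_{j,\chi}$ are pairwise non-isomorphic.

Embed $\sigma_j$ in a representation induced from $\rho_0$. The intertwining operators between $P$ and the opposite parabolic $\overline P$ then become restrictions of products of the operators in (ii) (\cite{Wal}, IV.1). They are injective in both directions, so $\pi_{j,\chi}\simeq i_{G\overline P}(\sigma_j\otimes\chi)$. By Frobenius reciprocity, $\sigma_j\otimes\chi$ occurs in the Jacquet module of every non-zero subrepresentation of $\pi_{j,\chi}$. By the second adjointness, the same is true for every non-zero quotient. Since it occurs only once, $\pi_{j,\chi}$ is irreducible. Induction in stages gives the rest of (1).

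By \eqref{E:herm}, the Hermitian dual of $\rho_0$ is conjugate to $\rho_0$ under $M$. So the Hermitian dual of $\sigma_j$ is some $\sigma_{j'}$, and for $\chi\in S$ that of $\pi_{j,\chi}$ is $\pi_{j',\chi}$. If $\pi_{j,\chi}$ is unitarizable, then $j'=j$, and $\sigma_j$ has a non-degenerate invariant Hermitian form. The induced form on the irreducible representation $\pi_{j,\chi}$ must be definite. Hence so is the form on $\sigma_j$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:mainproof}
The Bernstein components of $\calS$ are mutually orthogonal, so we may fix $\Omega$.

\medskip\noindent
{\em Step 1.} On $\calS^K$ an element $z\in\CC[T]^W$ acts as $ze_K\in\calH(G)$, hence by a bounded operator with adjoint $z^*$. The spectral theorem attaches to $v,v'\in\calS$ a measure on $T/W$. Its support is compact and consists of points where $z^*=\bar z$ for all $z$, that is, of points of $Y/W$. Let $\beta_{v,v'}$ be its $W$-invariant lift to $Y$. The moment function of $\beta_{v,v'}$ is $\nu\mapsto\la z_\nu v,v'\ra$. By Proposition \ref{P:moments} and Theorem \ref{T:moment},
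$$
\beta_{v,v'}=\sum_DR_D(v,v')\,\beta_D ,
$$
where the sum is finite and the $R_D(v,v')$ are toric fractions.

The decomposition is unique, and toric fractions are continuous. So for every $t\in D$ the expression $R_D(v,v')(t)$ is a $G$-invariant positive semi-definite Hermitian form on $\calS$. The center acts on the quotient $V_{D,t}$ by its radical through the character $t$.

Choose $K$ such that every representation in $\Omega$ is generated by its $K$-fixed vectors. Then $R_D$ vanishes if it vanishes on $\calS^K$. The moment functions for $v,v'\in\calS^K$ have a common type. Hence $R_D\ne0$ for only finitely many $D$.

\medskip\noindent
{\em Step 2.} Fix such a $D=t_0S$, and let $\chi\in S$ with $\Delta_0(\chi)\neq0$. A finitely generated subrepresentation of $V_{D,t_0\chi}$ is admissible, because the center acts on it by a character \cite{BD}. It is unitary, hence semisimple. By Lemma \ref{L:irr}, $V_{D,t_0\chi}$ is an orthogonal sum of isotypic components of the $\pi_{j,\chi}$. Let
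$$
R_D(v,v')(t_0\chi)=\sum_j\la v,v'\ra_{j,\chi}
$$
be the corresponding decomposition of the form.

Let $v,v'\in\calS^K$, with $K$ as in Step 1 or smaller. Put $\mathcal B=\CC[S_\CC][\Delta_0^{-1}]$. The homomorphism
$$
e_K\calH(G)e_K\otimes\mathcal B\longrightarrow\prod_j\End(\pi_{j,1}^K)\otimes\mathcal B
$$
defined by the families $\pi_{j,\chi}$ is surjective modulo every maximal ideal of $\mathcal B$, by Lemma \ref{L:irr}(1) and Burnside's theorem. Hence it is surjective. Let $\varepsilon_j$ be a preimage of the unit of the $j$-th factor. Then
$$
\la v,v'\ra_{j,\chi}=R_D\big(\varepsilon_j(\chi)v,v'\big)(t_0\chi).
$$
This is a rational function of $\chi$ whose denominator is a product of binomials. It is bounded on $S$, because $0\le\la v,v\ra_{j,\chi}\le R_D(v,v)(t_0\chi)$. By Lemma \ref{L:fraction}(2), it is a toric fraction. We extend the forms to all $\chi\in S$ by continuity.

Discard the $j$ for which the forms vanish identically. The remaining $\sigma_j$ are unitarizable, by Lemma \ref{L:irr}(2). The minors of the Gram matrix of $\la\ ,\ \ra_{j,\chi}$ on $\calS^K$ are rational in $\chi$, so its rank, finite or infinite, is the same for almost all $\chi$. Since $\dim\pi_{j,\chi}^K$ is constant, so is the multiplicity.

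\medskip\noindent
{\em Step 3.} Keep one coset $D$ in each $W$-orbit, and multiply its forms by the size of the orbit. The pairs $i=(D,j)$ then satisfy (1), (2) and (3).

Let $D^\circ$ be a fundamental domain in $D$ for its stabilizer in $W$. The map $\bigsqcup D^\circ\to T/W$ is injective outside a null set. After rescaling the forms by constants, we get an isometry from the $\Omega$-part of $\Pi$ into the direct integral of the completions of the $V_{D,t}$ over $\bigsqcup D^\circ$. Its image is stable under $\CC[T]^W$, hence under all bounded measurable functions. It contains a countable family of sections which is total in every fiber. So the isometry is onto. This proves (4). \qed

\subsection{Proof of Corollary \ref{C:disc}}
The map which sends $\chi$ to the cuspidal support of $\pi_{i,\chi}$ has finite fibers. So an integral of the $\pi_{i,\chi}$ has irreducible subrepresentations only at atoms of the measure. The Haar measure of $S_i$ has an atom only if $S_i$ is a point, and only finitely many Bernstein components have $K$-fixed vectors. This gives (1).

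For (2), disintegrate the Haar measure of $S_i$ along the restriction of characters to the center of $G$. The conditional measures are translates of the Haar measure of the kernel. They are atomic if the kernel is finite, and they have no atoms otherwise. \qed

\subsection{Proof of Theorem \ref{T:arith}}
Now $L=A$, $\rho=1$, and $W$ is the Weyl group, which acts on $T$ by automorphisms. The set $\grD(X)$ consists of the $D$ for which $R_D$ is non-zero on $\calS^{K_0}$.

\medskip\noindent
{\em Step 1.} For $v,v'\in\calS^{K_0}$ the moment function has a $\Gamma$-rational type. Indeed, we saw this for the matrix coefficients in \ref{SS:momentsproof}. Only the unramified principal series contributes to \eqref{E:hc} for $z_\nu e_{K_0}$. For it, the constants in the denominator of $\mu_\delta$ and the $c_{ij}$ of Lemma \ref{L:coef} are powers of $q^{1/2}$.

Let $D=u\,q^\xi S\subset Y$, with $u$ unitary and $\xi$ real. By \eqref{E:herm}, some $w$ fixes $S$ pointwise and satisfies $w\xi=-\xi$. So $\xi$ is orthogonal to the Lie algebra of $S$, for a rational $W$-invariant scalar product. Call a unitary coset with this property \emph{perpendicular}. A complex coset $tS_\CC$ contains exactly one perpendicular coset of $S$. If it contains a point of $\Hom(\Lam,\Gamma)$, then so does its perpendicular coset, because orthogonal projection preserves rational vectors.

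Now go through the induction in \ref{SS:momentproof}, using base points in $\Hom(\Lam,\Gamma)$. All the binomials can be taken with constants in $\Gamma$. Since $\Gamma$ is closed under extraction of roots, the new complex cosets again contain points of $\Hom(\Lam,\Gamma)$. The measures which we subtract have moment functions of $\Gamma$-rational type. This proves (1). It also shows that the constants in the denominators of the $R_D$ lie in $\Gamma$.

\medskip\noindent
{\em Step 2.} Put $k=\QQ(q^{1/2})$. The $k$-span $\calS_k$ of the half-densities $b_B$ is $G$-stable, and the scalar product takes values in $k$ on it. The Satake isomorphism is defined over $k$. So for $v\in\calS_k^{K_0}$ the moment function $f$ of $\beta_{v,v}$ takes values in $k$. Write $f=\sum f_D$, where $f_D$ is the moment function of $R_D(v,v)\beta_D$. Then $f=\sum\gamma\circ f_D$ as well.

The automorphism $\gamma$ preserves $\Gamma$ and the absolute values of its elements. So the geometric series which compute $f_D$ still converge absolutely after we apply $\gamma$. Let $D=s\,q^\xi S$. By the last assertion of Lemma \ref{L:sum}, $\gamma\circ f_D$ is the moment function of a toric fraction on the perpendicular coset $\gamma(s\,q^\xi)S$.

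We claim that moment functions of non-zero toric fractions on distinct perpendicular cosets are linearly independent. These cosets have distinct Zariski closures. Given a relation, take a coset $D$ of maximal dimension in it. Multiply by the denominator of its fraction, and by binomials which vanish on the other cosets but not identically on $D$. We get a non-zero trigonometric polynomial on $D$ all of whose Fourier coefficients vanish, which is absurd.

So $\gamma$ permutes the cosets which occur in $\beta_{v,v}$. Each member of $\grD(X)$ occurs for some such $v$. This proves (2).

\medskip\noindent
{\em Step 3.} A rational power $p^r$ lies in a cyclotomic field only if $2r\in\ZZ$. By Kummer theory, for every $l\in\ZZ$ there is a $\gamma\in\Aut(\CC)$ which fixes the roots of unity and satisfies $\gamma(p^r)=\exp(4\pi\sqrt{-1}\,lr)\,p^r$ for all $r\in\QQ$. It fixes $q^{1/2}$. By (2), the point $s\exp(4\pi\sqrt{-1}\,le\xi)\,q^\xi$ lies in $Y_w$ for some $w=w_l$. This means that $w\xi=-\xi$ and
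$$
\exp(8\pi\sqrt{-1}\,le\xi)=w(s)s^{-1}.
$$
Two of the elements $w_0,\dots,w_{|W|}$ coincide. Hence $4en\,\xi\in\Lam^\vee$ for some $n$ with $1\le n\le|W|$.

Finally, a spherical Hecke operator has norm at most its $L^1$-norm on every unitary representation. Since $T\to T/W$ is proper, $\xi$ lies in a bounded set independent of $X$. This proves (3). \qed

\section{Connection to the algebra $\calJ(G)$}\label{S:J}

\subsection{Constructible Schwartz functions}
The lemmas above also give a Paley--Wiener theorem for constructible functions. It shows that the shape of the example in the appendix to \cite{BK} is general. For the Iwahori part of $\calJ(G)$, the values of these functions were studied by means of \eqref{E:hc} in \cite{Daw}.

\begin{Thm}\label{T:J}
\begin{enumerate}
\item A function $f\in\calC(G)$ is constructible if and only if the matrix entries of all the operators $\pi_\chi(f)$ in \eqref{E:hc} are toric fractions.
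\item The constructible functions in $\calC(G)$ form a subalgebra, which is stable under $f\mapsto f^*$ and contains $\calJ(G)$.
\item Let $\bfX$ be as in \ref{SS:cases}(a), and assume that $L^2(X)$ is tempered. Then Theorem \ref{T:main} remains true for $\calS=\calJ(G)\cdot\calS_c(X)$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) If the entries are toric fractions, apply Lemma \ref{L:kernel} with $\nu=0$ to each of the finitely many components of $f$. Conversely, let $f$ be constructible. The Fourier coefficients of an entry of $\pi_\chi(f)$ are the absolutely convergent integrals $\int f(g)\psi(\nu,g)\,dg$, where $\psi$ is as in Corollary \ref{C:packet} with $R=1$. They are piecewise exponential by Lemma \ref{L:int}. By Lemma \ref{L:finite}, a product of binomials turns the entry into a trigonometric polynomial. The entry is continuous, so Lemma \ref{L:fraction}(2) applies.

(2) Toric fractions are closed under products and complex conjugation. This gives the first two assertions. Let $f\in\calJ(G)$, and put $\eta_P(\chi)=i_{GP}(\delta\otimes\chi)(f)$. This is a rational function of $\chi\in\Psi(M)$, regular when $|\chi|$ lies in the closed chamber attached to $P$. As $P$ varies over the parabolics with Levi group $M$, these chambers cover $\Psi(M)$. The various $\eta_P$ are conjugate by the standard intertwining operators. Those are products of rank one operators, so they are regular and invertible off the zeros of a product of binomials. Hence all poles of $\eta_P$ lie in these zeros. By Lemma \ref{L:fraction}(2), its entries are toric fractions. The argument also shows that $\calJ(G)$ has countable dimension.

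(3) Let $f,f'\in\calJ(G)$ and $v,v'\in\calS_c(X)$. Since $L^2(X)$ is tempered, the integral in
$$
\la z_\nu fv,f'v'\ra=\int_G\big(z_\nu(f'^{*}*f)\big)(g)\,\la gv,v'\ra\,dg
$$
converges absolutely \cite{CHH}. The function $g\mapsto\la gv,v'\ra$ is constructible by \ref{SS:momentsproof}. So the integral is piecewise exponential in $\nu$, by (1), (2) and Lemmas \ref{L:kernel} and \ref{L:int}. Now \ref{SS:mainproof} applies. A common type was used there only to bound the number of cosets. No new cosets appear here, because $\calS_c(X)$ is dense in $L^2(X)$.
\end{proof}

\section{Appendix: a $PGL(2)$-example}

\subsection{}
We illustrate Section \ref{S:moment} by a classical computation. Let $G=PGL(2,F)$, and let $d(g)$ be the distance by which $g$ moves the base vertex of the tree. For $0<r<1$ the function $r^{d(g)}$ is constructible, and it is positive definite (cf. \cite{Haa}). Put $u=q^{1/2}r$. Let $\varphi_z$ be the spherical function with Satake parameter $z^{\pm1}$, and let
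$$
\mu(z)=\frac{1+q^{-1}}2\cdot\frac{(1-z^2)(1-z^{-2})}{(1-q^{-1}z^2)(1-q^{-1}z^{-2})}
$$
be the spherical Plancherel density. We write $dz$ for the Haar probability measure on the unit circle.

For $u<1$, spherical inversion gives
\begin{equation}\label{E:pgl}
r^{d(g)}=\int_{|z|=1}\frac{(1-r^2)\,\mu(z)}{(1-uz)(1-uz^{-1})}\,\varphi_z(g)\,dz .
\end{equation}
The left side is a polynomial in $u$. When $u$ passes through $1$, the poles $z=u^{\pm1}$ cross the circle. So for $u>1$ we must add to the right side the residue term
$$
\frac{(1+q^{-1})(1-u^{-2})}{1-q^{-1}u^{-2}}\;\varphi_u(g),
$$
which is an atom in the complementary series.

\subsection{}
Here $T=\CC^\times$, and $Y$ is the union of the unit circle and the non-zero real numbers. The product
$$
\Delta=(1-uz)(1-uz^{-1})(1-q^{-1}z^2)(1-q^{-1}z^{-2})
$$
kills the atom and turns the density into a Laurent polynomial. This is the first step of the induction in \ref{SS:momentproof}. The second step finds the atom among the zeros of $\Delta$. At $u=1$ the density in \eqref{E:pgl} seems to have a pole at $z=1$, but the zero of $\mu$ cancels it, as Lemma \ref{L:fraction}(2) requires.

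In this example the atom can lie anywhere in the interval $1<u<q^{1/2}$. Theorem \ref{T:arith} says that only finitely many of these positions can occur in the spectrum of a variety.

\end{document}
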